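\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\TT}{\mathbb T^2}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\bW}{\mathbf W}
\newcommand{\tB}{\widetilde B}
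\newcommand{\bo}{\bar\omega}
\newcommand{\eps}{\varepsilon}

\title[2D Euler with Slowly Growing Dissipation]{Unique Ergodicity and Mixing for the 2D Euler Equations with Slowly Growing Dissipation and Hypoelliptic Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stochastic 2D Euler equations on the torus have a unique invariant measure whenever the symbol of a L\'evy-type dissipation tends to infinity, \emph{however slowly}, and the noise satisfies the Hairer--Mattingly condition. Four forced modes suffice, at any amplitude. Mixing is faster than every power of time. It is exponential if the symbol grows at least like $\log^2|k|$, in particular for every fractional Laplacian. For pure friction we prove uniqueness provided one sufficiently regular invariant measure exists.
\end{abstract}

\maketitle

\section{Introduction}

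In models of large scale two dimensional turbulence, energy enters through a few Fourier modes and is removed by a mechanism that depends only weakly on the wave number. This leads to the equations
\begin{equation}\label{eq:main}
d\omega+(\cL\omega+u\cdot\nabla\omega)\,dt=\sigma\,dW,\qquad u=K*\omega,\qquad \omega(0)=\omega_0,
\end{equation}
on $\TT=(\RR/2\pi\ZZ)^2$, where $K$ is the Biot--Savart kernel and $\cL$ is a Fourier multiplier with symbol $m(k)>0$. We ask how little dissipation, and how little noise, still single out one statistically steady state.

For $\cL=-\Delta$, Hairer and Mattingly \cite{HM06,HM08} proved unique ergodicity and exponential mixing under an algebraic condition on the forced modes, which does not involve their amplitudes. Constantin, Glatt-Holtz and Vicol \cite{CGV} considered $\cL=\Lambda^\gamma=(-\Delta)^{\gamma/2}$. They proved unique ergodicity in $H^r$, $r>2$, for every $\gamma>0$, provided that all modes $|k|\le N$ are forced, where $N$ depends on $\gamma$, $r$ and the size of the noise. They also observed that the argument of \cite{HM06} appears to extend to $\gamma>1$, while $\gamma\le1$ calls for other ideas. A shorter proof of their theorem was given in \cite{GMR}, and an exponential rate was obtained by Butkovsky, Kulik and Scheutzow \cite{BKS}. Both papers again force sufficiently many modes.

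Much less is known for pure friction, $\cL=\alpha$. Invariant measures on $L^\infty$ exist \cite{BF}. Uniqueness has been proved under strong damping, for bounded noise \cite{BFZ} and for certain multiplicative noises \cite{KTW}. The general case is a problem of Shirikyan, discussed in \cite{KTW}.

Here we weaken both hypotheses of \cite{CGV}. The noise need only satisfy the condition of \cite{HM06}, and power growth of the symbol is replaced by $m(k)\to\infty$.

There are two obstacles. The first is regularity. For $Y=\log\|\omega\|_{H^r}$ the energy method gives, roughly, $\dot Y\lesssim\|\omega\|_\infty Y-m(e^Y)$, which yields no uniform bound when $m$ is sublogarithmic. We therefore first estimate a logarithmic modulus of continuity of $\omega$. It controls $\|\nabla u\|_\infty$, transport amplifies it only at the rate $C\|\omega\|_\infty$, and an unbounded symbol damps it at any prescribed rate. Even so, $Y$ returns from large values only at linear speed, and we obtain moments of $Y$ but not of $\|\omega\|_{H^r}$.

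The second obstacle is that such weak bounds are not enough for the quantitative Malliavin calculus of \cite{HM06}. We use only that the linearized control problem has dense range, and cancel finitely many modes of the difference of two solutions by a shift of the noise. For bounded noise this strategy appears in work of Kuksin, Nersesyan and Shirikyan \cite{KNS}. For Brownian forcing it was developed by Liu and Lu \cite{LL} and by Liu, Lu and Shi \cite{LLS}, whose ``stable--compact'' criteria are the closest precedent for Sections~\ref{sec:coupling} and~\ref{sec:rates}. The criterion of \cite{LLS} assumes a geometric Lyapunov estimate, which we lack for slowly growing symbols. We give a complete argument, in which only one of the two coupled solutions has to satisfy Sobolev bounds.

\subsection{The Setting. Assumptions on the Dissipation and the Noise}
All vorticities have mean zero. We assume that
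\begin{equation}\label{eq:L}
\cL f(x)=\alpha f(x)+\frac12\int_{\TT}\big(2f(x)-f(x+z)-f(x-z)\big)J(z)\,dz .
\end{equation}
Here $\alpha\ge0$, the kernel $J\ge0$ is even and continuous away from $0$, $\int|z|^2J<\infty$, and $\cL\ne0$. The symbol $m(k)=\alpha+\int(1-\cos k\cdot z)J(z)\,dz$ satisfies $0<m(k)\le C|k|^2$ for $k\neq0$. By the Riemann--Lebesgue lemma, applied to truncations of $J$,
\[
m_\infty:=\lim_{|k|\to\infty}m(k)=\alpha+\int J\in(0,\infty].
\]
The class includes $\Lambda^\gamma$ for $0<\gamma<2$. With $\ell(s)=\log(e+1/s)$, the kernels $|z|^{-2}\ell(|z|)^j$ for $j=1,0,-1$ give symbols of order $\log^2|k|$, $\log|k|$ and $\log\log|k|$.

The noise is $\sigma W=\sum_{k\in\cZ}q_ke_kW^k$. The set $\cZ\subset\ZZ^2\setminus\{0\}$ is finite and symmetric, $q_k\ne0$, the $W^k$ are independent Brownian motions, and $e_k,e_{-k}$ are the sine and cosine with wave vectors $\pm k$. Throughout we assume that
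\begin{equation}\label{eq:H}
\cZ\text{ generates the group }\ZZ^2\text{ and contains two vectors of different lengths.}\tag{H}
\end{equation}
An example is $\cZ=\{\pm(1,0),\pm(1,1)\}$.

Write $B(f,g)=(K*f)\cdot\nabla g$ and $\tB(f,g)=B(f,g)+B(g,f)$. Up to sign,
\[
\tB(e^{ij\cdot x},e^{ik\cdot x})=(j^\perp\cdot k)(|j|^{-2}-|k|^{-2})e^{i(j+k)\cdot x}.
\]
By \cite[Proposition 4.4 and Corollary 4.5]{HM06}, under \eqref{eq:H} every nonzero lattice point is reached from $\cZ$ by steps $k\mapsto k+j$ with $j\in\cZ$, $j^\perp\cdot k\ne0$ and $|j|\ne|k|$. We use \eqref{eq:H} only through the following consequence.

\begin{lemma}[\bf Saturation]\label{lem:sat}
Let $\cG$ be a real vector space containing $e_j$ for all $j\in\cZ$. If $\tB(e_j,e_k)\in\cG$ whenever $j\in\cZ$ and $e_k\in\cG$, then $\cG$ contains every $e_k$.
\end{lemma}

\subsection{Solutions and the Markov Semigroup}
Fix $r>2$. For $\xi\in H^r$ and a continuous path $w$ with $w(0)=0$, subtracting $\sigma w$ turns \eqref{eq:main} into a deterministic equation. Since $\cL$ is a nonnegative multiplier, the energy method for the Euler equations \cite{MB} gives a unique local solution $\omega(t)=\Phi_t(\xi,w)$. It is bounded in $H^r$ and continuous in $H^s$ for $s<r$. The estimates of Section~\ref{sec:apriori} show that it is global, and smooth in space if $\xi$ is. The Markov semigroup on $H^r$ is $P_tf(\xi)=\E f(\Phi_t(\xi,W))$. Invariant measures are always probability measures.

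\subsection{Notation}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$, and $\Pi_N$ for the projection onto the modes $|k|\le N$. We set
\[
\Phi=\Phi_1,\qquad Y(\xi)=\log(2+\|\xi\|_{H^r}),\qquad c=\tfrac12\min\{1,\inf_{k\ne0}m(k)\}>0 .
\]
The space of continuous paths $w:[0,1]\to\RR^{\cZ}$ with $w(0)=0$ is $\cX$. It carries the Wiener measure $\bW$, and its Cameron--Martin space $\cH$ has norm $\|\dot h\|_{L^2(0,1)}$. Constants $C$ may depend on $r$, $\cL$ and $\sigma$. They never depend on the parameter $M$ used below, unless written $C_M$.

\subsection{Main Results}

\begin{theorem}[\bf Existence, Regularity and Uniqueness]\label{thm:unique}
Suppose that $m_\infty=\infty$. Then \eqref{eq:main} has exactly one invariant measure $\mu$ on $H^r$. It has full support in $L^2$, it is carried by $C^\infty$, and
\begin{equation}\label{eq:logmom}
\int\log^p(2+\|\xi\|_{H^s})\,d\mu(\xi)<\infty\qquad\text{for all }s,p\ge1 .
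\end{equation}
\end{theorem}

For $\cL=\Lambda^\gamma$ this is \cite[Theorem 1.5]{CGV}, with the large ball of forced modes replaced by \eqref{eq:H}. The proof also yields rates of convergence.

\begin{theorem}[\bf Mixing]\label{thm:mixing}
Suppose that $m_\infty=\infty$. For every $p\geq1$ there is $C_p$ such that
\begin{equation}\label{eq:poly}
\Big|P_tf(\omega_0)-\int f\,d\mu\Big|\le C_p(1+\|\omega_0\|)(1+t)^{-p}
\end{equation}
for all $t\ge0$, all $\omega_0\in H^r$ and all $1$-Lipschitz $f:L^2\to[-1,1]$. If moreover
\begin{equation}\label{eq:log2}
\liminf_{|k|\to\infty}\frac{m(k)}{\log^2|k|}>0,
\end{equation}
then the right side can be replaced by $C(1+\|\omega_0\|)e^{-\kappa t}$ for some $\kappa>0$.
\end{theorem}

Thus four modes give exponential mixing for every $\Lambda^\gamma$. Only the $L^2$ norm of the data enters, so the result extends to bounded vorticities; see Remark~\ref{rem:ext}.

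In the proof of uniqueness, the growth of $m$ serves only to produce one regular invariant measure. We therefore also obtain a statement at the endpoint $\gamma=0$.

\begin{theorem}[\bf Bounded Symbols and Pure Friction]\label{thm:friction}
Let $\cL$ be any operator of the form \eqref{eq:L}, for instance $\cL=\alpha$ with arbitrary $\alpha>0$.
\begin{itemize}
\item[(i)] If an invariant measure $\mu$ on $H^r$ satisfies $\int Y^2d\mu<\infty$, then there is no other invariant measure on $H^r$.
\item[(ii)] There is $\alpha_*=\alpha_*(r,\sigma)$ such that this measure exists for $\cL=\alpha\ge\alpha_*$.
\end{itemize}
\end{theorem}

This does not settle the case of weak friction. We cannot verify the hypothesis of (i) for small $\alpha$, and it may well fail there. We also do not know whether mixing is exponential without \eqref{eq:log2}.

\section{A Priori Estimates. Pathwise Bounds on a Unit Time Interval}\label{sec:apriori}

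In this section $w\in\cX$ and $\omega(t)=\Phi_t(\xi,w)$ for $0\le t\le1$. We put
\[
a=\sup_{t\le1}\|\omega(t)\|_\infty,\qquad I=\int_0^1\|\nabla u\|_\infty\,dt .
\]
Lemmas~\ref{lem:Lp} and~\ref{lem:reg} are proved for smooth $\xi$. They extend to $H^r$ by mollification, since the approximate solutions are bounded in $H^r$ and converge in $L^2$ by \eqref{eq:diff}.

\subsection{Estimates in $L^2$ and $L^\infty$}
For a small $\eps_0\in(0,1)$, fixed in the next proof, we measure the size of the noise by
\[
b=b(w)=1+\inf\{\|h\|_{\cH}:h\in\cH,\ \|w-h\|_\infty<\eps_0\}.
\]
This function is finite and upper semicontinuous on $\cX$, hence locally bounded. We have $\|w\|_\infty\le b$, and $b=1$ if $\|w\|_\infty<\eps_0$. Since $|b(w+h)-b(w)|\le\|h\|_\cH$, Borell's inequality \cite{Bo} gives $\bW(b>\operatorname{median}(b)+s)\le e^{-s^2/2}$. Therefore
\begin{equation}\label{eq:gauss}
\E\exp\big(b(W)^2/4\big)<\infty .
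\end{equation}
Borell's inequality is used in a similar way for rough differential equations in \cite{CLL}.

\begin{lemma}\label{lem:Lp}
There are $\lambda\in(0,1)$ and a norm $A(\xi)=\|\xi\|_\infty+C_*\|\xi\|$ such that
\begin{equation}\label{eq:Lp}
\|\omega(t)\|\le e^{-ct}\|\xi\|+Cb,\qquad A(\omega(1))\le\lambda A(\xi)+Cb,\qquad a\le C(A(\xi)+b).
\end{equation}
Moreover, if $|w|\le\eps<\eps_0$ on an interval $[0,T]$ of any length, then
\begin{equation}\label{eq:small}
\|\omega(T)\|\le e^{-cT}\|\xi\|+C\eps .
\end{equation}
\end{lemma}

\begin{proof}
Choose $h$ with $\|h\|_\cH\le b$ and $\|w-h\|_\infty<\eps_0$. With $Z=\sigma(w-h)$ and $\bo=\omega-Z$,
\begin{equation}\label{eq:shift}
\partial_t\bo+u\cdot\nabla\bo+\cL\bo=\sigma\dot h-\cL Z-u\cdot\nabla Z,\qquad\bo(0)=\xi .
\end{equation}
For $p=2,\infty$ we have $\|u\cdot\nabla Z\|_{L^p}\le C\|w-h\|_\infty\|\omega\|_{L^p}$. We apply the energy estimate, using $\cL\ge2c$, and the maximum principle \eqref{eq:max1} with $M=3c/2$. For $\eps_0$ small enough they give
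\begin{align*}
\tfrac d{dt}\|\bo\|&\le-c\|\bo\|+C|\dot h|+C\|w-h\|_\infty,\\
\tfrac d{dt}\|\bo\|_\infty&\le-c\|\bo\|_\infty+C\|\bo\|+C|\dot h|+C .
\end{align*}
The first line gives the first bound in \eqref{eq:Lp}, and with $h=0$ it gives \eqref{eq:small}. The second then gives $\|\omega(t)\|_\infty\le e^{-ct}\|\xi\|_\infty+C_0(\|\xi\|+b)$. Take $\lambda=(1+e^{-c})/2$ and $C_*=2C_0/(1-e^{-c})$.
\end{proof}

\subsection{Estimates for a Logarithmic Modulus and in $H^r$}
Regarding $f$ as a periodic function on $\RR^2$, define
\[
[f]=\sup_{x\ne y}|f(x)-f(y)|\,\ell(|x-y|)^2 .
\]
The modulus $\ell^{-2}$ satisfies the Dini condition. Hence, for $f$ of mean zero,
\begin{equation}\label{eq:dini}
\|f\|_\infty+\|\nabla K*f\|_\infty\le C[f]\le C\|\nabla f\|_\infty\le C\|f\|_{H^r}.
\end{equation}
We also recall from \cite{MB} the classical bounds
\begin{equation}\label{eq:BKM}
|u(x)-u(y)|\le C\|\omega\|_\infty|x-y|\,\ell(|x-y|),\qquad\|\nabla u\|_\infty\le C(1+\|\omega\|_\infty)Y(\omega).
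\end{equation}

\begin{lemma}\label{lem:reg}
For every $M\in(0,m_\infty)$ and $t\in[0,1]$,
\begin{align}
[\omega(t)]&\le e^{C(a+b)}\big(e^{-Mt}[\xi]+C_M\big),\label{eq:mod}\\
Y(\omega(t))&\le\max\{Y(\xi)-Mt,\,C_M\}+C(I+a+b).\label{eq:Y}
\end{align}
If \eqref{eq:log2} holds, then also
\begin{equation}\label{eq:Ylog2}
Y(\omega(t))\le Y(\xi)+C(a+b),\qquad Y(\omega(1))\le C(a+b).
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{eq:shift} with $h=0$ and $Z=\sigma w$. By \eqref{eq:BKM}, $[\cL Z+u\cdot\nabla Z]\le C(1+a)b$. Hence \eqref{eq:max2} gives
\[
\tfrac d{dt}[\bo]\le(Ca-M)[\bo]+C_M(1+a)b,
\]
and \eqref{eq:mod} follows.

Next let $X=\|\bo\|_{H^r}=\|\Lambda^{r+1}K*\bo\|$. We perform the $H^{r+1}$ energy estimate on the velocity form of \eqref{eq:shift}, using the Kato--Ponce inequality \cite{KP}
\[
\|\Lambda^s(f\cdot\nabla g)-f\cdot\nabla\Lambda^sg\|\le C\big(\|\nabla f\|_\infty\|\Lambda^sg\|+\|\Lambda^sf\|\|\nabla g\|_\infty\big).
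\]
Every Sobolev norm of $Z$ is $O(b)$, so we obtain
\begin{equation}\label{eq:Hr}
X\dot X+\langle\cL\Lambda^r\bo,\Lambda^r\bo\rangle\le C(\|\nabla u\|_\infty+b)X^2+Cb^2X .
\end{equation}
Only finitely many modes have $m(k)<M$, so the dissipative term is at least $MX^2-C_M\|\bo\|X$. By Gr\"onwall's inequality,
\[
2+\|\omega(t)\|_{H^r}\le e^{C(I+b)}\big(e^{-Mt}\|\xi\|_{H^r}+C_M(a+b^2)\big).
\]
The last bracket is at most $2(a+b^2)\max\{e^{-Mt}\|\xi\|_{H^r},C_M\}$. Taking logarithms gives \eqref{eq:Y}.

Now assume \eqref{eq:log2}, and put $Q=a+b\ge1$ and $y=\log X$. Suppose that $y\ge C'Q$, with $C'$ large. For $N=X^{1/(2r)}$ we have $\|\Pi_N\bo\|_{H^r}\le CQX^{1/2}\le X/2$. The dissipative term is therefore at least $c_1X^2y^2$ for some $c_1>0$. Also $\|\nabla u\|_\infty\le CQy$ by \eqref{eq:BKM}. Thus \eqref{eq:Hr} yields
\[
\dot y\le CQy-c_1y^2\le-c_1y^2/2\qquad\text{whenever }y\ge C'Q .
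\]
It follows that $y(t)\le\max\{y(0),C'Q\}$ and $y(1)\le\max\{2/c_1,C'Q\}$, which proves \eqref{eq:Ylog2}.
\end{proof}

\begin{remark}\label{rem:alpha}
If $\cL=\alpha\ge1$ and $M\le\alpha$, then $\eps_0$ and the constants in \eqref{eq:Lp}, \eqref{eq:mod} and \eqref{eq:Y} can be taken independent of $\alpha$. To see this, keep the full damping rate $\alpha$ in each differential inequality. The only source term that depends on $\alpha$ is $\cL Z=\alpha Z$, and $\int_0^t\alpha e^{-\alpha(t-s)}ds\le1$.
\end{remark}

\subsection{Estimates for the Difference of Two Solutions}
The constant in the next lemma involves only one of the two solutions.

\begin{lemma}\label{lem:diff}
Let $\Gamma=\Gamma(\xi,w)=e^I\int_0^1\|\nabla\omega\|_\infty dt$. For all $\xi'\in H^r$ and $t\le1$,
\begin{equation}\label{eq:diff}
\|\Phi_t(\xi',w)-\Phi_t(\xi,w)\|\le e^{-2ct}\|\xi'-\xi\|+\Gamma\|\xi'-\xi\|_{H^{-1}} .
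\end{equation}
Moreover, $\sup_{t\le1}\|\Phi_t(\xi',w')-\Phi_t(\xi,w)\|\to0$ as $\|\xi'-\xi\|+\|w'-w\|_\infty\to0$.
\end{lemma}

\begin{proof}
The difference $\rho=\omega'-\omega$ and its velocity $v=K*\rho$ solve
\[
\partial_t\rho+\cL\rho+u'\cdot\nabla\rho+v\cdot\nabla\omega=0,\qquad\partial_tv+\cL v+u'\cdot\nabla v+v\cdot\nabla u+\nabla\pi=0 .
\]
The second equation gives $\|v(t)\|\le e^I\|\xi'-\xi\|_{H^{-1}}$. The first gives $\frac d{dt}\|\rho\|\le-2c\|\rho\|+\|\nabla\omega\|_\infty\|v\|$. This proves \eqref{eq:diff}.

By Lemmas~\ref{lem:Lp} and~\ref{lem:reg}, the $H^r$ norm of $\Phi_t(\xi,w')$ and $\Gamma(\xi,w')$ are bounded for $w'$ near $w$. For the last claim we may therefore take $\xi'=\xi$. With $Z=\sigma(w'-w)$, the function $\bar\rho=\omega'-\omega-Z$ vanishes at $t=0$ and solves
\[
\partial_t\bar\rho+\cL\bar\rho+B(\omega',\bar\rho)+B(\bar\rho,\omega)=-\cL Z-B(\omega',Z)-B(Z,\omega).
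\]
The energy estimate gives $\|\bar\rho\|=O(\|w'-w\|_\infty)$.
\end{proof}

We define the \emph{cost} of a time step by $G=G(\xi,w)=1+Y(\xi)+\log(1+\Gamma)$. By \eqref{eq:diff}, and by \eqref{eq:Y} with $M=c$,
\begin{equation}\label{eq:G}
\|\Phi(\xi',w)-\Phi(\xi,w)\|\le e^{G-c}\|\xi'-\xi\|,\qquad G\le C\big(Y(\xi)+I+a+b\big).
\end{equation}

\section{Lyapunov Functions. Existence and Regularity of Invariant Measures}

We now study the chain $\xi_{k+1}=\Phi(\xi_k,w_k)$, where the $w_k$ are independent with law $\bW$. Its transition operator is $P_1$. We abbreviate $G_k=G(\xi_k,w_k)$, $b_k=b(w_k)$, $Y_k=Y(\xi_k)$, and so on.

\subsection{The Drift Condition}

\begin{proposition}\label{prop:lyap}
Suppose that $m_\infty=\infty$. In each of the following statements, $\cV\ge\max\{1,Y\}$ is a continuous function on $H^r$ that is bounded on bounded sets.
\begin{itemize}
\item[(a)] There is $\cV$ with $G\le e^{Cb}\cV(\xi)$ such that, for all $p,H\ge1$,
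\begin{equation}\label{eq:drift}
\|\cV(\Phi(\xi,\cdot))\|_{L^p(\bW)}\le\max\{\cV(\xi)-H,\,R_{p,H}\}.
\end{equation}
\item[(b)] Under \eqref{eq:log2} there are $\cV$ and $\lambda_1\in(0,1)$ with $G\le C(\cV(\xi)+b)^2$ and
\[
\cV(\Phi(\xi,w))\le\lambda_1\cV(\xi)+Cb .
\]
\end{itemize}
In both cases
\begin{equation}\label{eq:quiet}
\cV(\Phi(\xi,w))\le\max\{\cV(\xi),C\}\qquad\text{if }b(w)=1 .
\end{equation}
\end{proposition}

\begin{proof}
(a) By \eqref{eq:Lp} and \eqref{eq:mod}, $[\omega(t)]\le e^{C_1(A_0+b)}(e^{-Mt}[\xi]+C_M)$. Put $\nu=2C_1/(1-\lambda)$ and
\[
D(\xi)=e^{\nu A(\xi)}(1+[\xi]),\qquad\cV=Y+D^2 .
\]
Since $\nu\lambda+C_1=\nu-C_1$, we obtain for every $M$
\[
D_1\le e^{Cb}e^{(\nu-C_1)A_0}\big(e^{-M}[\xi]+C_M\big)\le e^{Cb}\big(e^{-M}D_0+C_M'\big).
\]
Here we used Young's inequality in the form $C_Me^{(\nu-C_1)A_0}\le e^{-M}e^{\nu A_0}+C_M'$. By \eqref{eq:dini} we also have $I+a+b\le e^{Cb}D_0$, which gives the bound on $G$. Combining these with \eqref{eq:Y}, for any two parameters $M$ and $M'$,
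\[
\cV_1\le\max\{Y_0-M,C_M\}+e^{Cb}\big(D_0+e^{-2M'}D_0^2+C_{M'}\big).
\]
The number $\beta=\|e^{Cb}\|_{L^p}$ is finite by \eqref{eq:gauss} and does not depend on $M$ or $M'$. First choose $M'$ with $\beta e^{-2M'}\le1/4$. Then
\[
\|\cV_1\|_{L^p}\le\max\{Y_0-M,C_M\}+\tfrac12D_0^2+\beta',\qquad\beta'=\beta^2+\beta C_{M'} .
\]
Now choose $M=H+\beta'$. If $Y_0-M\ge C_M$, the right side is at most $\cV_0-H$. Otherwise it is at most $\max\{D_0^2-H,\,2(C_M+\beta')+H\}$. This proves \eqref{eq:drift}. The same computation with $b=1$ proves \eqref{eq:quiet}.

(b) By \eqref{eq:Lp} and \eqref{eq:Ylog2}, $Y_1\le C_2(A_0+b)$. Hence $\cV=1+Y+2C_2A/(1-\lambda)$ satisfies the stated recursion with $\lambda_1=(1+\lambda)/2$, and \eqref{eq:quiet} follows. By \eqref{eq:BKM} and \eqref{eq:Ylog2}, $I\le C(a+b)(Y_0+a+b)$. Together with \eqref{eq:G} this bounds $G$.
\end{proof}

Taking $H=1$ in \eqref{eq:drift} and summing in time, we find that the function in (a) satisfies
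\begin{equation}\label{eq:sum}
P_1\cV^{p+1}\le\cV^{p+1}-\cV^p+C_p,\qquad\sum_{k<n}\E\cV_k^p\le\cV_0^{p+1}+C_pn .
\end{equation}

\subsection{Construction of a Regular Invariant Measure}

\begin{proposition}\label{prop:exist}
If $m_\infty=\infty$, then $P_1$ has an invariant measure $\mu$ satisfying \eqref{eq:logmom} and
\begin{equation}\label{eq:intG}
\int\E\,G(\xi,W)\,d\mu(\xi)<\infty .
\end{equation}
If $\cL=\alpha\ge\alpha_*(r,\sigma)$, it has one satisfying \eqref{eq:intG} and $\int Y^2d\mu<\infty$.
\end{proposition}

\begin{proof}
Let $\mu_n=\frac1n\sum_{k<n}P_k(0,\cdot)$. We may apply \eqref{eq:sum} with any $s\ge r$ in place of $r$. Hence the $\mu_n$ are tight in $H^r$, and any limit point $\mu$ integrates all powers of the corresponding functions $\cV$. This gives \eqref{eq:logmom} and \eqref{eq:intG}. If $f$ is bounded and continuous on $L^2$, then $P_1f$ is continuous on $H^r$ by Lemma~\ref{lem:diff}. So $\int P_1f\,d\mu=\int f\,d\mu$, and $\mu$ is invariant.

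For $\cL=\alpha$ it suffices to have \eqref{eq:drift} in $H^{r+1}$ with $p=3$ and $H=1$. By Remark~\ref{rem:alpha}, the parameters $M$ and $M'$ chosen in its proof do not depend on $\alpha\ge1$. They are admissible once $\alpha\ge\max\{1,M,M'\}$.
\end{proof}

\subsection{The Total Cost of Expensive Steps}
For $R,L\ge1$ define
\begin{equation}\label{eq:tau1}
\Xi_n=\sum_{k<n}G_k\mathbf 1_{\{G_k>R\}},\qquad\tau_1=\inf\{n:\Xi_n>cn/4+L\}.
\end{equation}

\begin{lemma}\label{lem:LD}
Suppose that $m_\infty=\infty$, and let $\xi_0$ range over a bounded subset of $H^r$. There are $R$ and $L$ such that, uniformly in $\xi_0$, we have $\Prb(\tau_1<\infty)\le1/4$ and $\Prb(\tau_1=n)=O(n^{-q})$ for every $q$. Under \eqref{eq:log2} the decay can be taken exponential.
\end{lemma}

\begin{proof}
It is enough to find $R$ for which $\Prb(\Xi_n>cn/4)$ decays as stated. Indeed, each $\Xi_n$ is tight uniformly in $\xi_0$, so $\sum_n\Prb(\Xi_n>cn/4+L)$ then tends to $0$ uniformly as $L\to\infty$.

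Let $\cV$ be as in Proposition~\ref{prop:lyap}(a), and let $\E_k$ denote conditioning on $w_0,\dots,w_{k-1}$. Then $\E_kG_k^2\le C_3\cV_k^2$. By \eqref{eq:sum}, the variables $F_k=G_k^2+C_3\cV_{k+1}^3$ satisfy $\E_kF_k\le C_3\cV_k^3+C$. Therefore
\[
R\,\Xi_n\le\sum_{k<n}G_k^2\le Cn+\mathcal M_n,\qquad\mathcal M_n=\sum_{k<n}(F_k-\E_kF_k).
\]
Burkholder's inequality and \eqref{eq:sum} give $\E|\mathcal M_n|^{2q}\le C_qn^{q-1}\sum_{k<n}\E F_k^{2q}\le C_qn^q$. Hence $\Prb(\mathcal M_n>n)\le C_qn^{-q}$, and we take $R=4(C+1)/c$.

Under \eqref{eq:log2} we use the function $\cV$ of Proposition~\ref{prop:lyap}(b). With $\phi(s)=(Cs^2-R)^+$,
\[
G_k\mathbf 1_{\{G_k>R\}}\le(2G_k-R)^+\le\phi(\cV_k)+\phi(b_k).
\]
By convexity, $\phi(\cV_{k+1})\le\lambda_1\phi(\cV_k)+(1-\lambda_1)\phi(C'b_k)$ with $C'\ge1$ independent of $R$. For large $R$ we have $\phi(\cV_0)=0$, and so $\Xi_n\le2\sum_{k<n}\phi(C'b_k)$. The summands are i.i.d. They have an exponential moment by \eqref{eq:gauss}, and their mean tends to $0$ as $R\to\infty$. Cram\'er's bound completes the proof.
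\end{proof}

\section{Coupling of Nearby Solutions. Uniqueness}\label{sec:coupling}

In this section and the next, $\cL$ is any operator of the form \eqref{eq:L}. A \emph{coupling} is a pair of chains $\xi_{k+1}=\Phi(\xi_k,w_k)$ and $\xi_{k+1}'=\Phi(\xi_k',w_k')$ such that, given the joint past, each of $w_k$ and $w_k'$ has law $\bW$. The time $\tau_1$ of \eqref{eq:tau1} always refers to the first chain.

\begin{proposition}[\bf Asymptotic Coupling]\label{prop:couple}
For all $R,L\ge1$ there are $\delta,c',C>0$ with the following property. If $\xi_0,\xi_0'\in H^r$ and $\|\xi_0-\xi_0'\|\le\delta$, then there are a coupling and a stopping time $\tau\le\tau_1$, depending measurably on the data, such that
\[
\|\xi_n-\xi_n'\|\le e^{-cn/2}\ \text{ for }n<\tau,\qquad\Prb(\tau<\tau_1)\le\tfrac14,\qquad\Prb(\tau=n<\tau_1)\le Ce^{-c'n}.
\]
\end{proposition}

We first deduce the uniqueness theorems from this and from Proposition~\ref{prop:irr} below.

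\begin{proof}[Proof of Theorems~\ref{thm:unique} and~\ref{thm:friction}]
We claim that if a $P_1$-invariant measure $\mu$ satisfies \eqref{eq:intG}, then $P_1$ has no other invariant measure. Some ergodic component $\mu_0$ of $\mu$ also satisfies \eqref{eq:intG}. Choose $R$ with $\int\E[G\mathbf 1_{\{G>R\}}]\,d\mu_0<c/4$. By Birkhoff's theorem there is a point $\xi_0$ such that, almost surely, $\lim\Xi_n/n<c/4$ and the empirical measures of $(\xi_n)$ converge weakly on $L^2$ to $\mu_0$. For this point, $\Prb(\tau_1<\infty)\le1/4$ when $L$ is large.

By Proposition~\ref{prop:couple}, from any $\xi_0'\in H^r$ with $\|\xi_0'-\xi_0\|<\delta$ the empirical measures converge to $\mu_0$ with probability at least $1/2$. By Proposition~\ref{prop:irr} and the Markov property, they do so with positive probability from every point of $H^r$. Thus every ergodic measure of $P_1$ equals $\mu_0$, which proves the claim. Since $P_t^*\mu$ is $P_1$-invariant, it follows that $P_t^*\mu=\mu$ for all $t$. Proposition~\ref{prop:irr} also shows that $\mu$ has full support in $L^2$.

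Together with Proposition~\ref{prop:exist}, this proves Theorem~\ref{thm:unique} and Theorem~\ref{thm:friction}(ii). For Theorem~\ref{thm:friction}(i), iterate \eqref{eq:Lp} to get $A_n\le\lambda^nA_0+C\sum_{k<n}\lambda^{n-1-k}b_k$. Letting $n\to\infty$ shows that every invariant measure has $\int A^2d\mu<\infty$. If also $\int Y^2d\mu<\infty$, then the stationary solution has $\E I<\infty$ by \eqref{eq:BKM}. So \eqref{eq:intG} follows from \eqref{eq:G}.
\end{proof}

\subsection{The Linearized Control Problem}
Let $\cX_0$ be the Borel set of paths in $\cX$ whose quadratic covariations along the dyadic partitions equal $\delta_{jk}t$ at every dyadic time $t$. Then $\bW(\cX_0)=1$. Given a solution $\omega^0=\Phi_\cdot(\xi^0,w^0)$, consider
\begin{equation}\label{eq:lin}
\partial_t\theta+\cL\theta+\tB(\omega^0,\theta)=\sigma\dot h,\qquad h\in\cH .
\end{equation}
Since $\omega^0$ is bounded in $H^r$ with $r>2$, energy estimates show that this problem is well posed in $L^2$ and in $H^1$. Let $\cJ_{s,t}$ be the solution operator for $h=0$. The next proof adapts the quadratic variation argument of Mattingly and Pardoux \cite{MP}. It uses no smoothing.

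\begin{lemma}[\bf Dense Range]\label{lem:dense}
If $\xi^0\in H^r$ and $w^0\in\cX_0$, then the vectors $\int_0^1\cJ_{t,1}\sigma\dot h(t)\,dt$, $h\in\cH$, are dense in $L^2$.
\end{lemma}

\begin{proof}
Let $\varphi$ be orthogonal to all of them, and put $\varphi_t=\cJ_{t,1}^*\varphi$. For smooth $g$, Duhamel's formula applied to the constant function $g$ gives
\begin{equation}\label{eq:adj}
\langle\varphi,g\rangle=\langle\varphi_t,g\rangle+\int_t^1\langle\varphi_s,\cL g+\tB(\omega^0(s),g)\rangle\,ds .
\end{equation}
Thus $\varphi_t$ is bounded in $L^2$ and Lipschitz in $H^{-2}$. Likewise, $\bo=\omega^0-\sigma w^0$ is bounded in $H^r$ and Lipschitz in $H^{r-2}$. Fix $\vartheta\in(\frac12,1)$ with $2\vartheta\le r-1$. By interpolation, $\varphi_t$ is $\vartheta$-H\"older in $H^{-2\vartheta}$, while $\tB(\bo,g)$ is bounded in $H^{2\vartheta}$ and $\vartheta$-H\"older in $L^2$. Hence the functions
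\[
f_0(t)=\langle\varphi_t,\cL g+\tB(\bo(t),g)\rangle,\qquad f_j(t)=q_j\langle\varphi_t,\tB(e_j,g)\rangle\quad(j\in\cZ)
\]
are $\vartheta$-H\"older.

Let $\cG$ be the space of smooth $g$ with $\langle\varphi_t,g\rangle=0$ for all $t$. By the choice of $\varphi$ it contains $e_j$ for $j\in\cZ$. If $g\in\cG$, then \eqref{eq:adj} gives $f_0+\sum_jf_jw^0_j\equiv0$. Taking increments over the points $t_i=i2^{-n}$, we find
\[
\sum_i\Big(\sum_{j\in\cZ}f_j(t_i)\big(w^0_j(t_{i+1})-w^0_j(t_i)\big)\Big)^2=O(2^{n(1-2\vartheta)})\longrightarrow0 .
\]
Since $w^0\in\cX_0$, the left side tends to $\sum_j\int_0^1f_j^2dt$. So $\tB(e_j,g)\in\cG$ for all $j\in\cZ$. By Lemma~\ref{lem:sat}, $\cG$ contains every $e_k$, and therefore $\varphi=\varphi_1=0$.
\end{proof}

\subsection{Coupling over One Time Step}

\begin{lemma}\label{lem:step}
Let $\cK$ be a closed ball in $H^r$ and let $\eps>0$. There are $\delta_*,C_\sharp>0$ with the following property. For $\xi\in\cK$ and $\xi'\in H^r$ with $\|\xi'-\xi\|\le\delta_*$, one can construct paths $w,w'$ of law $\bW$, measurably in $(\xi,\xi')$, with one of three outcomes:
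\begin{itemize}
\item[(i)] the step \emph{contracts}, and then $\|\Phi(\xi',w')-\Phi(\xi,w)\|\le e^{-c}\|\xi'-\xi\|$;
\item[(ii)] the step is \emph{idle}, and then $w'=w$; this has probability at most $\eps$;
\item[(iii)] the step \emph{fails}; this has probability at most $C_\sharp\|\xi'-\xi\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\eta=\xi'-\xi$. We give $\cK$ the $L^2$ metric, in which it is compact.

\emph{Step 1: a local control.} Fix $(\xi^0,w^0)\in\cK\times\cX_0$. We find a bounded linear map $h:L^2\to\cH$ of finite rank and a radius $\delta_0>0$ such that
\begin{equation}\label{eq:local}
\|\Phi(\xi+\eta,w+h(\eta))-\Phi(\xi,w)\|\le e^{-c}\|\eta\|
\end{equation}
whenever $\xi\in\cK$, $\|\xi-\xi^0\|+\|w-w^0\|_\infty<\delta_0$ and $\|\eta\|\le\delta_0$.

Let $3\eps_1=e^{-c}-e^{-2c}$. By Section~\ref{sec:apriori}, $\Gamma\le\Gamma_0$ for all data within $H^r$ distance $1$ of $\cK$ and all paths near $w^0$. Fix $N\ge\Gamma_0/\eps_1$. Apply Lemma~\ref{lem:dense} to approximate $-\cJ_{0,1}e_k$ for each $|k|\le N$. This gives a map $h$ such that the solution of \eqref{eq:lin} with $\theta(0)=\Pi_N\eta$ and control $h(\eta)$ satisfies
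\[
\|\theta(1)\|\le\eps_1\|\eta\|,\qquad\sup_{t\le1}\|\theta(t)\|_{H^1}\le C\|\eta\| .
\]
In this step the constants may depend on $\cK,\xi^0,w^0,N$ and $h$.

Let $\omega=\Phi_\cdot(\xi,w)$ and $\omega''=\Phi_\cdot(\xi+\Pi_N\eta,w+h(\eta))$. For small $\delta_0$ we have $\|\Pi_N\eta\|_{H^r}\le1$. So \eqref{eq:diff}, with $\omega''$ as the reference solution, gives
\[
\|\Phi(\xi+\eta,w+h(\eta))-\omega''(1)\|\le(e^{-2c}+\Gamma_0/N)\|\eta\|\le(e^{-2c}+\eps_1)\|\eta\| .
\]
The remainder $\varrho=\omega''-\omega-\theta$ vanishes at $t=0$ and solves
\[
\partial_t\varrho+\cL\varrho+B(\omega'',\varrho)+B(\varrho,\omega)=-B(\omega''-\omega^0,\theta)-B(\theta,\omega-\omega^0).
\]
Since $\|B(f,g)\|\le C\|f\|_{H^1}\|g\|_{H^1}$, the energy estimate gives
\[
\|\varrho(1)\|\le C\|\eta\|\sup_{t\le1}\big(\|\omega''-\omega^0\|_{H^1}+\|\omega-\omega^0\|_{H^1}\big).
\]
The supremum tends to $0$ with $\delta_0$, by Lemma~\ref{lem:diff} and interpolation with the $H^r$ bounds. Thus $\|\varrho(1)\|\le\eps_1\|\eta\|$ for small $\delta_0$, and \eqref{eq:local} follows.

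\emph{Step 2: a random choice of control.} Take a compact set $\cX_1\subset\cX_0$ with $\bW(\cX_1)\ge1-\eps$. Cover $\cK\times\cX_1$ by finitely many of the balls from Step 1, with maps $h_1,\dots,h_n$, and let $\delta_*$ be the least of their radii. Choose Lipschitz functions $\chi_1,\dots,\chi_n\ge0$ on $\cK\times\cX$ that vanish outside the respective balls, and whose sum is at most $1$ and equals $1$ on $\cK\times\cX_1$. Put $\chi_0=1-\sum_{i\ge1}\chi_i$ and $h_0=0$.

Sample $w$ from $\bW$. Then sample an index $i$ with probability $\chi_i(\xi,w)$, and set $\tilde w=w+h_i(\eta)$. With respect to $\bW$, the law of $\tilde w$ has density
\[
g(v)=\sum_{i=0}^n\chi_i(\xi,v-h_i(\eta))\,\mathcal E_i(v),
\]
where $\mathcal E_i$ is the Cameron--Martin density of the shift by $h_i(\eta)$. We have $\|\mathcal E_i-1\|_{L^1(\bW)}\le\|h_i(\eta)\|_\cH$ and $\sum_{i\geq0}\chi_i=1$. Since the $\chi_i$ are Lipschitz, it follows that $\|g-1\|_{L^1(\bW)}\le C_\sharp\|\eta\|$.

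With probability $\min\{1,1/g(\tilde w)\}$ set $w'=\tilde w$. Otherwise declare failure, and draw $w'$ from the density proportional to $(1-g)^+$. Then $w'$ has law $\bW$, and failure has probability $\int(g-1)^+d\bW\le C_\sharp\|\eta\|$. A step that does not fail is idle if $i=0$, and contracts by \eqref{eq:local} if $i\ge1$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Proposition~\ref{prop:couple}]
Apply Lemma~\ref{lem:step} with $\cK=\{Y\le R\}$ and $\eps=c/(8R)$. At step $k$ we use that lemma if $\xi_k\in\cK$ and $\|\xi_k-\xi_k'\|\le\delta_*$. Otherwise we take $w_k'=w_k$. Let $N_n$ be the number of idle outcomes of the lemma among the first $n$ steps. Define
\[
\tau_2=\inf\{n:RN_n>cn/4+L'\},\qquad\tau_3=\inf\{n:\text{step }n-1\text{ fails}\},\qquad\tau=\tau_1\wedge\tau_2\wedge\tau_3 .
\]
By Azuma's inequality, $\Prb(\tau_2=n)\le\exp(-\eps^2n/2-\eps L'/R)$. Fix $L'$ so that $\Prb(\tau_2<\infty)\le1/8$, and require that $\delta e^{L+L'}\le\min\{1,\delta_*\}$.

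We claim that, for $n<\tau$,
\[
\|\xi_n-\xi_n'\|\le\delta\exp(-cn+\Xi_n+RN_n)\le\delta e^{L+L'}e^{-cn/2}.
\]
We argue by induction, so the distance at earlier times is at most $\delta_*$. A contracting step multiplies it by at most $e^{-c}$. Any other step that does not fail has $w_k'=w_k$, and multiplies it by at most $e^{G_k-c}$ by \eqref{eq:G}. If $G_k>R$, this loss is counted in $\Xi_n$. If $G_k\le R$, then $\xi_k\in\cK$, so the step is idle and the loss is counted in $RN_n$. This proves the claim.

It follows that $\Prb(\tau=\tau_3=n+1)\le C_\sharp\delta e^{L+L'}e^{-cn/2}$. For small $\delta$ these probabilities sum to at most $1/8$.
\end{proof}

\section{Irreducibility}

The next result is a form of the controllability theorem of Agrachev and Sarychev \cite{AS}. We give a short proof by scaling, in the manner of \cite{GHM}.

\begin{proposition}\label{prop:irr}
If $\xi'\in H^r$ and $O\subset L^2$ is open and nonempty, then $P_t(\xi',O)>0$ for all large $t$.
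\end{proposition}

\begin{proof}
Let $S$ be the set of $\xi\in H^r$ such that the conclusion holds for every $L^2$ neighborhood of $\xi$. It is closed in $H^r$ for the $L^2$ topology. Wiener measure charges every open set of paths. Hence $0\in S$ by \eqref{eq:small}. For the same reason, Lemma~\ref{lem:diff} and the Markov property give $\Phi_s(\xi,w)\in S$ whenever $\xi\in S$, $w\in\cX$ and $s\le1$.

Let $\cG$ be the vector space of smooth $g$ with $S+\RR g\subset S$. It suffices to show that $\cG$ contains every $e_k$. We use the following consequence of the energy estimate: if $\omega^{\rm a}$ solves the same equation as $\omega$ up to an error $F$, then
\begin{equation}\label{eq:approx}
\tfrac d{dt}\|\omega-\omega^{\rm a}\|\le\|\nabla\omega^{\rm a}\|_\infty\|\omega-\omega^{\rm a}\|+\|F\| .
\end{equation}

Let $\xi\in S$, $j\in\cZ$ and $\beta\in\RR$. Choose $w$ with $\sigma w(t)=(t/s)\beta e_j$, and take $\omega^{\rm a}=\xi+\sigma w$. On $[0,s]$ both $\|F\|$ and $\|\nabla\omega^{\rm a}\|_\infty$ are $O(1)$. So $\Phi_s(\xi,w)\to\xi+\beta e_j$ in $L^2$ as $s\to0$, and therefore $e_j\in\cG$.

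Next let $g\in\cG$, and take $w=0$ and $\omega^{\rm a}(t)=\xi+s^{-1/2}g-(t/s)B(g,g)$. The terms of order $s^{-1}$ cancel, so on $[0,s]$ both $\|F\|$ and $\|\nabla\omega^{\rm a}\|_\infty$ are $O(s^{-1/2})$. By \eqref{eq:approx},
\[
S\ni\Phi_s(\xi+s^{-1/2}g,0)-s^{-1/2}g\longrightarrow\xi-B(g,g)\qquad\text{in }L^2\text{ as }s\to0 .
\]
Thus $S-B(g,g)\subset S$. If $e_j,e_k\in\cG$, take $g=e_j+\beta e_k$, for which $B(g,g)=\beta\tB(e_j,e_k)$. Since $\beta\in\RR$ is arbitrary, $\tB(e_j,e_k)\in\cG$. Lemma~\ref{lem:sat} completes the proof.
\end{proof}

\section{Rates of Mixing}\label{sec:rates}

We repeat the coupling of Proposition~\ref{prop:couple} until it succeeds. For renewal arguments of this type see \cite[Chapter 3]{KS} and \cite{LLS}.

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
We treat both rates together. In the \emph{polynomial case}, $\cV$ is as in Proposition~\ref{prop:lyap}(a) and $\psi(s)=s^p$. In the \emph{exponential case}, $\cV$ is as in Proposition~\ref{prop:lyap}(b) and $\psi(s)=e^{\kappa s}$, where $\kappa\le c/2$ will be small.

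\emph{Step 1: recurrence.} Put $\cU(\xi,\xi')=\cV(\xi)+\|\xi'\|$. There is $R_0$ such that every coupling satisfies
\begin{equation}\label{eq:pair}
\E\psi(\cU_1+s)\le\psi\big(\max\{\cU_0-1,R_0\}+s\big),\qquad s\ge0 .
\end{equation}
In the polynomial case, \eqref{eq:drift} and \eqref{eq:Lp} give
\[
\|\cU_1\|_{L^p}\le\max\{\cV_0-H,R_{p,H}\}+e^{-c}\|\xi_0'\|+C_p,
\]
and we take $H=C_p+1$ and use Minkowski's inequality. In the exponential case, $\cU_1\le\lambda_1\cU_0+C(b(w_0)+b(w_0'))$. By \eqref{eq:gauss} and Jensen's inequality, one $R_0$ then works for all $\kappa\le1$.

Let $T$ be the hitting time of $\cB=\{\cU\le R_0+1\}$. By \eqref{eq:pair}, $\psi(\cU_n+n+s)$ is a supermartingale up to time $T$. Hence
\begin{equation}\label{eq:hit}
\E\psi(T+s)\le\psi(\cU_0+s).
\end{equation}
Inequality \eqref{eq:pair} also holds for $\psi^2$, with another $R_0$. Iterating it shows that any coupling started in $\cB$ has $\E\psi(\cU_n+n)^2\le Cn\psi(n)^2$ for $n\ge1$.

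\emph{Step 2: one trial.} By \eqref{eq:quiet} there is $R_1$ such that, starting in $\cB$, we have $\cV_n\le R_1$ as long as $b_0=\dots=b_{n-1}=1$. Let $R,L$ be given by Lemma~\ref{lem:LD} for the set $\{\cV\le R_1\}$, and let $\delta$ be given by Proposition~\ref{prop:couple}. Drive both solutions by the same noise, and consider the event that this noise stays small. By \eqref{eq:small} there are $n_0\geq1$ and $p_0>0$ such that, from any point of $\cB$,
\[
\Prb\big(\cV_{n_0}\le R_1,\ \|\xi_{n_0}-\xi_{n_0}'\|\le\delta\big)\ge p_0 .
\]

A trial starts in $\cB$ with these $n_0$ steps. If the displayed event does not occur, set $\varsigma=n_0$. If it does, continue with the coupling of Proposition~\ref{prop:couple} and set $\varsigma=n_0+\tau$. When $\varsigma<\infty$, use the same noise from time $\varsigma$ until the pair is in $\cB$, and let $\Theta$ be the total duration. When $\varsigma=\infty$, put $\Theta=\infty$.

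Uniformly over $\cB$ we have $\Prb(\Theta=\infty)\ge p_0/2$. Moreover $\Prb(\varsigma=n)$ decays faster than every power of $n$. In the exponential case it decays exponentially, at a rate independent of $\kappa$. By \eqref{eq:hit} and the Cauchy--Schwarz inequality,
\[
\E[\psi(\Theta);\Theta<\infty]\le\sum_n\E[\psi(\cU_n+n);\varsigma=n]\le C\sum_n\Prb(\varsigma=n)^{1/2}n^{1/2}\psi(n)\le C,
\]
provided $\kappa$ is small. In the exponential case we decrease $\kappa$ further, so that H\"older's inequality gives $\E[e^{\kappa\Theta};\Theta<\infty]\le1-p_0/4$.

\emph{Step 3: repeated trials.} Start from $(0,\xi')$, wait until time $T$, and run trials one after another. Let $T_*$ be the starting time of the first infinite trial. The probability that the first $j$ trials are finite is at most $(1-p_0/2)^j$. We use Minkowski's inequality in the polynomial case and sum a geometric series in the exponential case. In both we obtain $\E\psi(T_*)\le C\psi(1+\|\xi'\|)$. On the event $T_*+n_0\le n/2$ we have $\|\xi_n-\xi_n'\|\le e^{-cn/4}$. Hence, for $n\ge1$,
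\begin{equation}\label{eq:rate}
|P_nf(\xi')-P_nf(0)|\le C\,\psi(1+\|\xi'\|)/\psi(n/2).
\end{equation}

Iterating \eqref{eq:Lp} gives
\begin{equation}\label{eq:L2it}
\|\omega(s)\|\le e^{-cs}\|\omega_0\|+C\sum_{k\le s}e^{-c(s-k)}b_k .
\end{equation}
By \eqref{eq:gauss} and Jensen's inequality, the sum has all exponential moments, uniformly in $s$. In particular $\int\psi(1+\|\xi'\|)\,d\mu(\xi')<\infty$. Integrating \eqref{eq:rate} against $\mu$ shows that it remains true with $\int f\,d\mu$ in place of $P_nf(0)$.

Finally let $t\ge4$. If $\|\omega_0\|>e^{ct/2}$, the left side of \eqref{eq:poly} is at most $2\le2\|\omega_0\|e^{-ct/2}$. Otherwise put $n=\lfloor t/2\rfloor$. Then $\E\psi(1+\|\omega(t-n)\|)\le C$ by \eqref{eq:L2it}. By the Markov property, the left side of \eqref{eq:poly} is at most $C/\psi(n/2)$. This proves both rates.
\end{proof}

\begin{remark}\label{rem:ext}
(i) Let $\omega_0\in L^\infty$. By Lemma~\ref{lem:Lp} and Yudovich's energy argument, which needs only $\cL\ge0$, the solutions with mollified data converge in $H^{-1}$ to the unique solution with bounded vorticity. The bounds of Theorem~\ref{thm:mixing} pass to this limit when $f$ is $1$-Lipschitz on $H^{-1}$. So for $m_\infty=\infty$, the measure $\mu$ is also the only invariant measure carried by $L^\infty$.

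(ii) Under \eqref{eq:log2}, mixing is also exponential for bounded Lipschitz functions $f$ on $H^s$, for any $s\ge1$. Indeed, the second bound in \eqref{eq:Ylog2} holds for every Sobolev index and involves only $a+b$. Hence $\sup_{t\ge1}\E\|\omega(t)\|_{H^{s+1}}<\infty$, and $\mu$ has the same moment. Replacing $f$ by $f\circ\Pi_N$ therefore costs $O(1/N)$, with a constant depending on $\|\omega_0\|_\infty$. Now apply Theorem~\ref{thm:mixing} with $N=e^{\kappa t/(2s)}$.
\end{remark}

\appendix

\section{Maximum Principles with Arbitrary Damping Rate}

Propagation of Dini and logarithmic moduli by the Euler flow is well known; see \cite{Ko} and \cite[Lemma 2.7]{DMS}. The two-point argument below is in the spirit of \cite{KNV}. What we need in addition is the damping term $-M$.

\begin{lemma}
Let $u=K*\omega$, and let $f$ be smooth in space, absolutely continuous in time, and solve $\partial_tf+u\cdot\nabla f+\cL f=F$. For $0<M<m_\infty$ and almost every $t$,
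\begin{align}
\tfrac d{dt}\|f\|_\infty&\le-M\|f\|_\infty+C_M\|f\|+\|F\|_\infty,\label{eq:max1}\\
\tfrac d{dt}[f]&\le(C\|\omega\|_\infty-M)[f]+C_M\|f\|+[F].\label{eq:max2}
\end{align}
If $\cL=\alpha$, one may take $M=\alpha$ and $C_M=0$.
\end{lemma}

\begin{proof}
Since $J$ is continuous away from $0$, there is a smooth even kernel $J_M$ with $0\le J_M\le J$ and $\alpha+\int J_M\ge M$. Then
\[
\cL f=\cL_Mf+Mf-J_M*f,
\]
where $\cL_M$ has the form \eqref{eq:L}, with kernel $J-J_M\ge0$ and a nonnegative constant term. Put $F_M=F+J_M*f$, and note that $\|J_M*f\|_\infty+[J_M*f]\le C_M\|f\|$. At a positive maximum of $f$ we have $\nabla f=0$ and $\cL_Mf\ge0$. The same holds for $-f$, and \eqref{eq:max1} follows.

For \eqref{eq:max2} put $d=|x-y|$ and $Q(x,y)=(f(x)-f(y))\ell(d)^2$. The function $Q$ tends to $0$ on the diagonal, $f$ is periodic, and $\ell$ is decreasing. So if $[f]>0$, then $Q$ attains its maximum $[f]$ at a pair $x\ne y$. At this pair $\nabla_xQ=\nabla_yQ=0$. Also $f(x+z)-f(y+z)\le f(x)-f(y)$ for all $z$, so $\cL_Mf(x)\ge\cL_Mf(y)$. Applying $\partial_t+u(x)\cdot\nabla_x+u(y)\cdot\nabla_y$ to $Q$ at this pair, we obtain
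\[
\partial_tQ\le-MQ+[F_M]+2Q\,\frac{|\ell'(d)|}{\ell(d)}\,|u(x)-u(y)| .
\]
Since $|\ell'(d)|\le1/d$, the last term is at most $C\|\omega\|_\infty Q$ by \eqref{eq:BKM}. For almost every $t$, the derivative of the maximum equals $\partial_tQ$ at a maximizing pair. This proves \eqref{eq:max2}.
\end{proof}

\end{document}
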